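\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\CC}{\mathbb C}\nc{\VV}{\mathbb V}\nc{\BB}{\mathbb B}\nc{\A}{\mathbf A}
\nc{\Y}{\mathcal Y}\nc{\F}{\mathcal F}\nc{\E}{\mathcal E}\nc{\M}{\mathcal M}
\nc{\N}{\mathcal N}\nc{\K}{\mathcal K}\nc{\OO}{\mathcal O}\nc{\PP}{\mathcal P}
\nc{\fD}{\mathfrak D}\nc{\g}{\mathfrak g}\nc{\z}{\mathfrak z}\nc{\gh}{\widehat{\mathfrak g}}
\nc{\Gch}{{\check G}}\nc{\crit}{{\mathrm{crit}}}\nc{\out}{{\mathrm{out}}}
\nc{\Bun}{\on{Bun}}\nc{\Gr}{\on{Gr}}\nc{\Rep}{\on{Rep}}\nc{\Op}{{\on{Op}}}
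\nc{\Loc}{\on{Loc}}\nc{\KL}{\on{KL}}\nc{\inv}{\on{inv}}\nc{\ch}{\on{ch}}
\nc{\Hom}{\on{Hom}}\nc{\sgn}{\on{sgn}}\nc{\IC}{\on{IC}}
\nc{\Ran}{{\mathsf{Ran}}}\nc{\Vect}{\mathsf{Vect}}\nc{\Eig}{\mathsf{Eig}}

\begin{document}

\title{On multiplicity one for wildly ramified Hecke eigensheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex reductive group with connected center and simply-laced root system, and let $\sigma$ be a $\Gch$-local system on a punctured curve, with arbitrary irregular singularities. We prove a strong multiplicity one theorem: the cuspidal Hecke eigensheaves with eigenvalue $\sigma$ and a given Whittaker level structure are all multiples of a single object, whose endomorphisms are scalars. The Fourier expansion, on which the argument for $GL_n$ rests, is replaced by the functor of global sections at level $-h+1$. For self-dual groups such as $E_8$, we also show that a cuspidal eigensheaf of any level is assembled from critical level Kac--Moody modules, whose central characters are given by arbitrary oper structures on $\sigma$ at the punctures.
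\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over $\CC$. Throughout, $G$ is a connected reductive group whose center is connected and whose root system is simply-laced. Examples are $GL_n$ and the adjoint groups of types $A$, $D$, $E$. We choose a pinning of $G$, with maximal torus $T$ and maximal unipotent subgroup $N$, and write $\Gch$ for the Langlands dual group.

Let $X$ be a smooth projective connected curve, $S\subset X$ a finite non-empty set, and $U=X-S$. For $m\geq1$, let $\Bun_G^m$ be the stack of $G$-bundles on $X$ trivialized over the divisor $mS$. The ramified geometric Langlands program seeks to decompose the category of $\fD$-modules on $\Bun_G^m$ according to $\Gch$-local systems $\sigma$ on $U$. This paper concerns the multiplicity with which a given $\sigma$ occurs. We place no restriction on the singularities of $\sigma$ along $S$.

\ssec{The function theoretic model}

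\sssec{}
A cusp form on $GL_n$ is the sum of its Whittaker expansion. Combined with the uniqueness of local Whittaker models, this gives the multiplicity one theorem \cite{Sh}, and also its strong form: a cuspidal representation is determined by its unramified Hecke eigenvalues.

For other groups the expansion fails. One still expects a \emph{generic} cuspidal representation to be determined by its Langlands parameter.

\sssec{}\label{sssec:Jm}
Following \cite{Ro} and \cite{Ra2}, genericity can be expressed at finite level. Let $J_m\subset G[[t]]$ be the preimage of $N(\CC[t]/t^m)$. Let $\psi:J_m\to\mathbb G_a$ be the character that extracts the coefficient of $t^{m-1}$ from the sum of the simple root coordinates. After conjugation by $t^{-m\check\rho}$, the pairs $(J_m,\psi)$ approximate $N((t))$ with a non-degenerate character.

Choose a coordinate at each $x\in S$. We say that a $\fD$-module on $\Bun_G^m$ has \emph{Whittaker level} if, at each $x\in S$, it is $J_m$-equivariant against the pullback along $\psi$ of the exponential $\fD$-module. The geometric form of the above expectation is the following.

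\begin{thm}[Main Theorem]\label{thm:main}
Let $\sigma$ be any $\Gch$-local system on $U$ and let $m\geq1$. The category of cuspidal Hecke eigensheaves on $\Bun_G^m$ of Whittaker level and with eigenvalue $\sigma$ is either zero or equivalent to the category of vector spaces.
\end{thm}

Here an eigensheaf is a critically twisted $\fD$-module in cohomological degree zero. It is not assumed to be holonomic or even coherent. The eigenproperty is imposed only over $U$, which is what makes this a \emph{strong} multiplicity one theorem.

\ssec{The main trick}

\sssec{}
Beraldo \cite{Ber} geometrized the Whittaker expansion: for $GL_n$ and $PGL_n$, he embedded $\fD(\Bun_G)$ fully faithfully into the extended Whittaker category. Such an embedding controls multiplicities because the local unramified Whittaker category is free of rank one over $\Rep(\Gch)$. The hard part is full faithfulness, and there he uses the mirabolic subgroup.

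There is a second functor from global to local objects, that of taking sections as a module over a Kac--Moody algebra. On cuspidal objects it is fully faithful for soft reasons, for every group and at every level. At the critical level $-h$, where it is normally used, its target is far larger than $\Rep(\Gch)$.

\sssec{}
We take sections at level $-h+1$ instead, that is, after tensoring with the theta line bundle $\Theta$. Enlarging the center, we may assume that the coweight lattice of $G$ is even and unimodular. We call such groups \emph{self-dual} (Definition \ref{defn:selfdual}). Two things then happen.

First, the Hecke functors carry the vacuum module to the Weyl modules, and every Weyl module arises in this way. So the unramified local category is again free of rank one over $\Rep(\Gch)$. As a result, the sections of an eigensheaf are governed by a module, supported at $S$, over the chiral Hecke algebra $\A_\sigma$ of Beilinson and Drinfeld.

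Second, near a point of $S$, the algebra $\A_\sigma$ is the tensor product of a central quotient of the critical vacuum module with a lattice vertex algebra $L$. Since $L$ has only one irreducible module, we are reduced to a local question at the critical level, which is answered by Raskin's affine Skryabin theorem.

\ssec{What is done in this paper}

Up to its last step, the argument applies to any level structure. Write $\Bun_G^\infty=\lim_m\Bun_G^m$. Cohomology of this space will mean the direct sum over its connected components.

\begin{thm}\label{thm:local-global}
Let $G$ be self-dual and let $\F\neq0$ be a cuspidal Hecke eigensheaf on $\Bun_G^m$ with eigenvalue $\sigma$. For each $x\in S$, let $\chi_x$ be any oper structure on the restriction of $\sigma$ to the punctured disc at $x$. Then
$$H^i(\Bun_G^\infty,\F\otimes\Theta)\simeq M^i\otimes L^{\otimes S},$$
where $M^i$ carries commuting actions of the critical Kac--Moody algebras at the points $x\in S$, with central characters $\chi_x$. Moreover:
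\begin{itemize}
\item[(a)] almost all the $M^i$ vanish, but not all of them;
\item[(b)] $\F\otimes\Theta$ is an iterated extension of shifted localizations of the $\A_\sigma$-modules $M^i\otimes L^{\otimes S}$;
\item[(c)] if $\F$ is equivariant at $x$ for a connected subgroup $H\subset G[[t]]$ against a character of $\on{Lie}(H)$, then each $M^i$ is integrable for the same pair.
\end{itemize}
\end{thm}

Parts (a) and (c) are a local-global compatibility: a local type can occur in an eigensheaf only if it occurs in a critical level module with central character $\chi_x$.

Section \ref{sec:background} collects the results that we quote. Section \ref{sec:local} is the local study of level $-h+1$, and Section \ref{sec:loc} proves the localization theorem with level structure. Theorem \ref{thm:local-global} is proved in Section \ref{sec:fact} and Theorem \ref{thm:main} in Section \ref{sec:main}.

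We do not prove that eigensheaves exist, although the proof gives a formula for the eigensheaf when there is one. Cuspidality is a hypothesis, as in the classical theorem. The method does not apply to groups that are not simply-laced.

\ssec{Relation to the geometric Langlands program}

\sssec{}
Without ramification, multiplicity one is the last step in the proof of the geometric Langlands conjecture \cite{GLC5}. That proof uses the non-vanishing of Whittaker coefficients \cite{FR} and the geometry of the stack of local systems on a complete curve. We use none of these. Parts of the strategy have been carried over to Iwahori level in \cite{Fae} and \cite{Nam}. With irregular singularities, the results on multiplicities that we know in the literature concern special situations on $\mathbb P^1$, such as \cite{AF} and \cite{HNY}.

Frenkel and Gaitsgory predict that eigensheaves with full level structure form the tensor product, over $x\in S$, of the categories of critical level modules with central character $\chi_x$; see \cite{FG} and \cite{Fr}. Theorem \ref{thm:main} is the uniqueness that this prediction implies at Whittaker level. Theorem \ref{thm:local-global} establishes part of the prediction at every level.

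\sssec{}
Several ingredients come from elsewhere. The chiral Hecke algebra, and the proposal to obtain eigensheaves from its chiral homology at negative level, are due to Beilinson and Drinfeld; see \cite{FBZ} and \cite{Bei}. The idea that a unit shift of level turns Hecke operators into Wilson operators belongs to quantum Langlands duality \cite{FGo}.

Proposition \ref{prop:coset} is a critical level form of the coset construction of \cite{ACL}, in the spirit of \cite{CG}, and we claim no priority for it. Theorem \ref{thm:loc} is the version with level structure of a known localization theorem (\cite{Ga}, \cite{GLC2}). We prove both in the form we need. What is new here is the use of this level to determine ramified eigensheaves on a global curve.

\section{Notation and background}\label{sec:background}

\ssec{Conventions}

\sssec{}
All $\fD$-modules are left modules. Restriction means derived restriction of the underlying $\OO$-module, which is the $!$-pullback. For a finite set $I$, the left adjoint $\int_{X^I}$ of pullback along $X^I\to\on{pt}$ is right t-exact.

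The Ran space is $\Ran=\on{colim}X^I$, the colimit being over non-empty finite sets and surjections, and $\int_\Ran=\on{colim}\int_{X^I}$. Both $\Ran$ and its subspace $\Ran_y$ of subsets containing a given point $y$ are homologically contractible \cite{BD1}. We refer to \cite{BD1} and \cite{GLC2} for factorization algebras and categories.

\sssec{}\label{sssec:mf}
We write $\Vect$ for the abelian category of vector spaces, and call a category \emph{multiplicity-free} if it is zero or equivalent to $\Vect$. Suppose that a $\CC$-linear category has direct sums and direct summands, and admits a fully faithful functor to $\Vect$ that preserves direct sums. Then it is multiplicity-free, as one sees by splitting an idempotent of rank one.

\ssec{Eigensheaves}

\sssec{}\label{sssec:eigen}
Put $\Y=\Bun_G^m$ and fix a square root of the canonical bundle of $X$. By geometric Satake, the factorization category $\Rep(\Gch)$ acts over $U$ on critically twisted $\fD$-modules on $\Y$. We denote this and all other Hecke actions by $\star$.

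A Hecke eigensheaf with eigenvalue $\sigma$ is such a $\fD$-module $\F$, together with isomorphisms $V\star\F\simeq\F\boxtimes V_\sigma$ on $\Y\times U^J$ for $V\in\Rep(\Gch^J)$, compatible with tensor products and factorization.

Equivalently, let $R_\sigma$ be the commutative factorization algebra in $\Rep(\Gch)$ of functions on the torsor $\sigma$. Its fiber at a point of $U$ is the regular representation $\OO(\Gch)$. An eigensheaf structure is an action of $R_{\sigma,J}$ on $\F\boxtimes\OO_{U^J}$ for each $J$, compatible with factorization.

A morphism $\F_1\boxtimes V_\sigma\to\F_2\boxtimes V_\sigma$ is determined by its fiber at one point. Hence a morphism of $\fD$-modules between eigensheaves is a morphism of eigensheaves as soon as it commutes with the Hecke isomorphisms at a single point $z\in U$.

\sssec{}
Let $P$ be a proper standard parabolic, with unipotent radical $N_P$ and Levi quotient $M$. Consider
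$$\Y\xleftarrow{\ p\ }\Y\times_{\Bun_G}\Bun_P\xrightarrow{\ q\ }\Y_M,$$
where $\Y_M$ classifies $M$-bundles with an equivariant map to $G/N_P$ over $mS$. A fiber of $q$ is the stack of torsors under a twisted form of $N_P$, trivialized over $mS$. The critical twisting descends along $q$. One says that $\F$ is \emph{cuspidal} if $q_*p^!\F=0$ for all $P$.

Let $g$ be the genus of $X$. Let $\Y^\circ\subset\Y$ be the open substack where the Harder--Narasimhan coweight $\lambda$ satisfies $\langle\alpha,\lambda\rangle\leq 2g+m|S|$ for every simple root $\alpha$. It meets each component of $\Y$ in a quasi-compact substack.

\begin{lem}\label{lem:cusp}
A cuspidal $\fD$-module is the derived $*$-extension of its restriction to $\Y^\circ$.
\end{lem}

\begin{proof}
Take a geometric point outside $\Y^\circ$, a simple root $\alpha$ that violates the inequality, and the corresponding maximal parabolic $P$. The canonical reduction of the bundle induces a $P$-reduction. The vector bundles attached to the central series of $N_P$ have all their slopes greater than $2g+m|S|$, so their twists by $-mS$ have no $H^1$.

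The fiber of $q$ through this reduction is therefore the classifying stack of a unipotent group. By base change, the $!$-fiber of $\F$ at our point vanishes.
\end{proof}

This is the only consequence of cuspidality that we use.

\ssec{Self-dual groups}

\begin{defn}\label{defn:selfdual}
A reductive group with connected center is \emph{self-dual} if its coweight lattice $\Lambda$ is given a positive definite even unimodular form $(\,,)$ under which each coroot corresponds to its root.
\end{defn}

\begin{lem}\label{lem:cover}
There is a surjection $\widetilde G\to G$ from a self-dual group whose kernel is a central torus.
\end{lem}

\begin{proof}
As the center is connected, the weight lattice splits as $X^*(T)=Q\oplus C$, where $Q$ is the root lattice. Define a symmetric form on it by setting $(\alpha,\mu)=\langle\mu,\check\alpha\rangle$ for the simple roots $\alpha$, and by taking a large even multiple of a positive definite integral form on $C\times C$. The result is even and positive definite.

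By \cite{Ni}, this lattice embeds primitively in a positive definite even unimodular lattice $\Lambda$. Let $\widetilde G$ have root datum $(\Lambda,\Phi,\Lambda,\Phi)$, where $\Phi$ is the root system of $G$. Both $\Lambda/Q$ and $\Lambda/X^*(T)$ are torsion-free, which gives the assertions about the center and the kernel.
\end{proof}

\emph{From now until Section \ref{ssec:descent}, $G$ is self-dual.} We identify weights with coweights and write $r$ for the rank of $\Lambda$.

\sssec{}
The quadratic form $(\lambda,\lambda)/2$ comes from an extension of $G$ by $K_2$. This gives a factorizable central extension of the loop group, of level $(\,,)$, and a line bundle $\Theta$ on $\Bun_G$; see \cite{BrD} and \cite{TZ}. Set
$$\kappa=\kappa_\crit+(\,,).$$
On a simple factor with Coxeter number $h$, this is the level $-h+1$. Tensoring with $\Theta$ identifies critically twisted $\fD$-modules with $\kappa$-twisted ones, and we use it to transport the Hecke action to level $\kappa$.

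The central extension acts, compatibly with factorization, on $L=\Gamma(\Gr_G,\Theta)^\vee$. By the Frenkel--Kac--Segal theorem in the geometric form of \cite{Zh}, restriction to $\Gr_T$ identifies $L$ with the lattice vertex algebra of $\Lambda$. That paper treats simply connected groups. Our case follows, because each component of $\Gr_G$ is a $T((t))$-translate of the product of $\Gr_{G_{\mathrm{sc}}}$ with the neutral component of $\Gr_{Z(G)}$.

\ssec{Kac--Moody modules}

All modules are smooth. Let $\KL$ be the DG category of $G[[t]]$-integrable $\gh_\kappa$-modules. It is compactly generated by the Weyl modules $\VV^\lambda$, for $\lambda\in\Lambda$ dominant. Put $\VV=\VV^0$, and let $\inv=R\Hom(\VV,-)$ be the functor of $G[[t]]$-invariants. We write $\KL_J$ and $\VV_J$ for the versions over $X^J$, and $\VV_\crit$ for the critical vacuum module.

We quote five results.

\begin{thm}[\cite{GK}]\label{thm:GK}
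The module $\VV$ is simple.
\end{thm}

Indeed, for a simple simply-laced Lie algebra, the vacuum module of level $k$ fails to be simple exactly when $k+h$ is a non-negative rational number not of the form $1/n$. Here $k+h=1$. The center of $\g$ contributes a Fock module at non-degenerate level, which is simple.

\begin{thm}[\cite{DLM}]\label{thm:DLM}
Every module over the vertex algebra $L$ is a direct sum of copies of $L$.
\end{thm}

\begin{thm}[Feigin--Frenkel, Beilinson--Drinfeld; see \cite{BD2}, \cite{Ra1}, \cite{GLC2}]\label{thm:BD}
The center $\z=\VV_\crit^{G[[t]]}$ is the algebra of functions on the $\fD$-scheme $\Op$ of $\Gch$-opers. It is a polynomial algebra on generators of energies $d_i+n$, where $n\geq0$ and $d_1,\dots,d_r$ are the degrees of $\g$.

Let $R_\Op$ be the algebra in $\Rep(\Gch)$ of functions on the universal local system over $\Op$. The action of $\z=(R_\Op)^\Gch$ on $\VV_\crit$ extends to an action of $R_\Op$, compatible with factorization. Equivalently, $V\star\VV_\crit\simeq V_\Op\otimes_\z\VV_\crit$, compatibly with tensor products and factorization.
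\end{thm}

\begin{thm}[\cite{FZ}]\label{thm:FZ}
Every $\Gch$-local system on the punctured disc admits an oper structure.
\end{thm}

Opers on the punctured disc are the continuous characters of the center $\mathfrak Z$ of the completed enveloping algebra of $\gh_\crit$.

\begin{thm}[\cite{Ra2}]\label{thm:Ra}
Let $m\geq1$. Conjugation by $t^{-m\check\rho}$, followed by a shift of the Drinfeld--Sokolov reduction, is a fully faithful functor from the abelian category of $(J_m,\psi)$-integrable $\gh_\crit$-modules to that of discrete $\mathfrak Z$-modules. It is $\mathfrak Z$-linear and preserves direct sums.
\end{thm}

This combines the affine Skryabin theorem with the full faithfulness and t-exactness, up to shift, of the functors from the adolescent Whittaker categories to the Whittaker category.

\section{The chiral Hecke algebra at level $-h+1$}\label{sec:local}

\ssec{Hecke functors and Weyl modules}

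\sssec{}\label{sssec:B}
Consider the vertex algebra
$$\BB=\VV_\crit\otimes L.$$
The diagonal currents have level $\kappa$ and define a homomorphism $\VV\to\BB$. By the tensor identity, $\BB$ is the $\gh_\kappa$-module induced from the $\g[[t]]$-module $L$. In particular it is free over $U_-=U(t^{-1}\g[t^{-1}])$.

Since $L$ is a representation of the extended loop group, the functor $-\otimes L$ is equivariant for the loop group. It therefore commutes with convolution, over every power of $X$. By Theorem \ref{thm:BD}, $\BB$ is a module over $R_\Op$, compatibly with factorization.

\begin{prop}\label{prop:weyl}
Let $V^\lambda$ be the irreducible representation of $\Gch$ of highest weight $\lambda$. Then $V^\lambda\star\VV\simeq\VV^\lambda$.
\end{prop}

The opposite sign convention for translations would replace $\lambda$ by $-w_0\lambda$ on one side. This makes no difference below.

\begin{proof}
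Put $M=V^\lambda\star\VV$.

\emph{Step 1: $M$ is a projective $U_-$-module in degree zero.} The coefficient of the vacuum vector is a $\g[t^{-1}]$-invariant functional on $\BB$. It defines a map from $\BB$ to the contragredient of $\VV$, which is non-zero on $\VV$. By Theorem \ref{thm:GK}, its restriction to $\VV$ is an isomorphism. So $\VV$ is a direct summand of $\BB$. It follows that $M$ is a direct summand of $V^\lambda\star\BB\simeq\BB^{\oplus\dim V^\lambda}$.

\emph{Step 2: the character of $M$.} We use characters for $T$ and loop rotation. Set
$$\Delta=e^\rho\prod_{\alpha>0}(1-e^{-\alpha})\prod_{n\geq1}\Big((1-q^n)^r\prod_{\alpha}(1-q^ne^\alpha)\Big),
\qquad \mathbf e(\beta)=e^\beta q^{((\beta,\beta)-(\rho,\rho))/2}.$$
With the Sugawara grading,
\begin{equation}\label{eqn:weyl-char}
\Delta\cdot\ch\VV^\mu=\sum_{w\in W}\sgn(w)\,\mathbf e(w(\mu+\rho)).
\end{equation}

The module $M$ is the complex of $\kappa$-twisted sections of $\IC^\lambda$ on $\Gr_G$. Filter $\IC^\lambda$ by $*$-extensions from Iwahori orbits. The sections of the delta module at $t^\nu$ have character $t^\nu(\ch\VV)$, the translate of $\ch\VV$ under the extended affine Weyl group.

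To pass from the delta module to the $*$-extension from the orbit through $t^\nu$, one replaces distributions by functions in the directions tangent to the orbit. This multiplies the character by $-1$ for each such direction and re-expands it in the negative affine roots. By additivity,
$$\ch M=\sum_{\nu}\epsilon_\nu\cdot t^\nu(\ch\VV),$$
where $\epsilon_\nu$ is the Euler characteristic of the costalk at $t^\nu$ of the perverse sheaf $\IC^\lambda$. By \cite{MV}, we have $\epsilon_\nu=(-1)^{2(\rho,\nu)}\dim V^\lambda(\nu)$.

The affine denominator is anti-invariant of level $-\kappa_\crit$, and $\kappa-\kappa_\crit=(\,,)$. So (\ref{eqn:weyl-char}) gives
$$\Delta\cdot t^\nu(\ch\VV)=(-1)^{2(\rho,\nu)}\sum_w\sgn(w)\,\mathbf e(w\rho+\nu).$$
Applying the linear map $e^\beta\mapsto\mathbf e(\beta)$ to the Weyl character formula, we obtain
$$\Delta\cdot\ch M=\sum_{\nu,w}\dim V^\lambda(\nu)\sgn(w)\,\mathbf e(w\rho+\nu)=\sum_w\sgn(w)\,\mathbf e(w(\lambda+\rho)).$$
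Thus $\ch M=\ch\VV^\lambda$.

\emph{Step 3.} A graded projective $U_-$-module that is bounded below is graded free. By Step 2, $M$ is freely generated by its subspace of lowest energy, which is the irreducible $G$-module of highest weight $\lambda$. This subspace is killed by $t\g[[t]]$. Hence $M\simeq\VV^\lambda$.
\end{proof}

\begin{lem}\label{lem:inv}
We have $\inv(\VV)=\CC$, and $\inv(\VV^\lambda)=0$ for $\lambda\neq0$.
\end{lem}

\begin{proof}
On a graded module, the difference between the grading operator and the Sugawara operator $L_0$ commutes with $\gh_\kappa$. It defines an element of the center of the category of graded modules. So if $\VV$ and $\VV^\lambda$ are graded by $L_0$, the groups $\on{Ext}^i(\VV,\VV^\lambda)$ are concentrated in energy zero.

These groups are computed by the relative Chevalley complex $C^\bullet(\g[[t]],\g;\VV^\lambda)$. Its $i$-th term has energies at least $i+(\lambda,\lambda+2\rho)/2$. This number is positive unless $i=0$ and $\lambda=0$, and in that case the part of energy zero is the vacuum line.
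\end{proof}

\ssec{Local eigen-objects}

\sssec{}
The \emph{chiral Hecke algebra} is $\A=\OO(\Gch)\star\VV$. By Proposition \ref{prop:weyl},
$$\A\simeq\bigoplus_\lambda\VV^\lambda\otimes(V^\lambda)^*.$$
More generally, we have factorization algebras
$$\A_{\sigma,J}=R_{\sigma,J}\star\VV_J\ \text{ on }U^J,\qquad \A_{\Op,J}=R_{\Op,J}\star\VV_J\ \text{ on }X^J.$$
All their fibers lie in degree zero. So they are flat sheaves, and correspond to chiral algebras $\A_\sigma$ and $\A_\Op$ in the sense of \cite{BD1}.

\begin{lem}\label{lem:eigen}
Let $M$ be an $\OO(\Gch)$-module in $\KL$. The $\OO(\Gch)$-linear map $\inv(M)\otimes\A\to M$ extending the evaluation $\inv(M)\otimes\VV\to M$ is an isomorphism.
\end{lem}

\begin{proof}
The cone $C$ is an $\OO(\Gch)$-module. By Lemma \ref{lem:inv} we have $\inv(\A)=\CC$, so $\inv(C)=0$. For any $\OO(\Gch)$-module, $V\star C$ is a sum of $\dim V$ copies of $C$. Proposition \ref{prop:weyl} and adjunction now give
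$$R\Hom(\VV^\lambda,C)\simeq\inv\big((V^\lambda)^*\star C\big)=0$$
for every dominant coweight $\lambda$. Since $\Lambda$ is unimodular, these are all the dominant weights. The Weyl modules generate $\KL$, so $C=0$.
\end{proof}

The same proof applies after extending the ground field, to several copies of $\KL$, and after tensoring $\KL$ with another DG category.

\ssec{Passage to the critical level}

\begin{prop}\label{prop:coset}
There is an isomorphism of chiral algebras $\A_\Op\simeq\BB$, compatible with the homomorphisms from $\z$ and from $\VV$.
\end{prop}

\begin{proof}
By Section \ref{sssec:B}, the map $\VV_J\to\BB_J$ extends uniquely to an $R_{\Op,J}$-linear map $\A_{\Op,J}\to\BB_J$. By uniqueness these maps are compatible with factorization, so they define a homomorphism of chiral algebras.

We check that it is bijective on a fiber. After trivializing the universal torsor, it becomes the $\OO(\Gch)$-linear map $\z\otimes\A\to\BB$. By Lemma \ref{lem:eigen}, it suffices to prove that $\z\to\inv(\BB)$ is an isomorphism.

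Filter $L$ by energy. This induces an exhaustive increasing filtration of $\BB$ whose quotients are sums of Weyl modules. By Lemma \ref{lem:inv}, $\inv(\BB)$ lies in degree zero and has the same graded dimension as $L^G$. Put $\varphi=\prod_{n\geq1}(1-q^n)$. From $\ch L=\varphi^{-r}\sum_{\beta\in\Lambda}e^\beta q^{(\beta,\beta)/2}$ we get
$$\ch L^G=\varphi^{-r}\sum_w\sgn(w)\,q^{(\rho,\rho-w\rho)}
=\varphi^{-r}\prod_{\alpha>0}\big(1-q^{(\rho,\alpha)}\big)
=\prod_{i=1}^r\prod_{n\geq d_i}(1-q^n)^{-1}.$$
The last equality holds because the number of positive roots of height $n$ equals the number of $i$ with $d_i>n$. The right side is the graded dimension of $\z$. As $\z$ injects into $\BB$, we are done.
\end{proof}

\begin{cor}\label{cor:modules}
Let $x\in S$, and let $\chi$ be an oper structure on the restriction of $\sigma$ to the punctured disc at $x$.
\begin{itemize}
\item[(a)] The functor $M\mapsto M\otimes L$ is an equivalence from $\gh_\crit$-modules with central character $\chi$ to chiral $\A_\sigma$-modules supported at $x$.
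\item[(b)] If $M\otimes L$ is integrable for a connected subgroup of $G[[t]]$ against a character, then so is $M$.
\item[(c)] The category of $(J_m,\psi)$-integrable $\A_\sigma$-modules supported at $x$ is multiplicity-free.
\end{itemize}
\end{cor}

\begin{proof}
Modules supported at $x$ depend only on the restriction of the chiral algebra to the punctured disc \cite[\S3.6]{BD1}. There $\A_\sigma$ is the quotient of $\A_\Op$ defined by $\chi$. By Proposition \ref{prop:coset}, its modules are the modules over $\VV_\crit\otimes L$ on which the center acts by $\chi$. Now (a) follows from Theorem \ref{thm:DLM}.

For (b), note that $M\otimes1$ is a $\g[[t]]$-submodule of $M\otimes L$ isomorphic to $M$. Part (c) follows from (a), (b), Theorem \ref{thm:Ra} and Section \ref{sssec:mf}.
\end{proof}

By Theorem \ref{thm:FZ}, part (c) holds for every $\sigma$.

\section{Localization with level structure}\label{sec:loc}

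In this section the level divisor may be any $\sum_{x\in S}m_x\,x$ with $m_x\geq0$. This will allow us to add an unramified point to $S$.

\ssec{The functors}

\sssec{}
Let $I$ be a finite set, possibly empty. Let $\Y_I\to\Y\times X^I$ classify the trivializations of the bundle on the formal neighborhood of $S\cup\{y_a\}_{a\in I}$ that extend the level structure. It is a torsor under an affine group scheme $K_I$ over $X^I$. The Kac--Moody algebra $\gh_{\kappa,I}$ of the punctured neighborhood acts on sections of $\kappa$-twisted $\fD$-modules over $\Y_I$.

For $\E\in\fD_\kappa(\Y)$, let $\Gamma_I(\E)$ be the direct sum, over the components of $\Y$, of the derived direct images to $X^I$ of the $\OO$-module $\E|_{\Y_I}$. It is a $(\gh_{\kappa,I},K_I)$-module in $\fD$-modules on $X^I$.

\sssec{}
The constant currents in the center of $\g$ are central in $\gh_{\kappa,I}$. They act on the summand of $\Gamma_I(\E)$ indexed by $\gamma\in\pi_1(G)$ through the weight of $\Theta$, which is $(\gamma,-)$ up to a fixed sign. These characters are distinct, because $\pi_1(G)$ is torsion-free.

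Let $\K_I$ be the DG category of $(\gh_{\kappa,I},K_I)$-modules on $X^I$ that are direct sums of generalized eigenspaces for these characters. See \cite{GLC2} and \cite{Nam} for such categories of modules. The functor of sections $\fD_\kappa(\Y\times X^I)\to\K_I$ has a right t-exact left adjoint $\Loc_I$. Its fiber at $\PP\in\Y$ is the complex of coinvariants
\begin{equation}\label{eqn:fiber}
\Loc_I(\M)_\PP=C_\bullet(\g_\out,\M_\PP),\qquad \g_\out=\Gamma(U-\{y_a\}_{a\in I},\g_\PP).
\end{equation}
Here $\M_\PP$ is the twist of $\M$ by the $K_I$-torsor defined by $\PP$.

Put $\K_\Ran=\lim_I\K_I$, the limit along restrictions to diagonals. We obtain adjoint functors
$$\Loc:\K_\Ran\rightleftarrows\fD_\kappa(\Y):\Gamma,\qquad
\Loc(\M)=\underset{I}{\on{colim}}\int_{X^I}\Loc_I(\M_I).$$
If each $\M_I$ lies in degrees $\leq0$, then so does $\Loc(\M)$.

\ssec{Fully faithfulness}

\begin{thm}\label{thm:loc}
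Suppose that $\E$ is a $*$-extension from an open substack $\Y^\circ$ that is quasi-compact in each component. Then the counit $\Loc\Gamma(\E)\to\E$ is an isomorphism. In particular, $\Gamma$ is fully faithful on such objects.
\end{thm}

\begin{proof}
We may work one component at a time, and so assume $\Y^\circ$ quasi-compact. Put $\M=\Gamma(\E)$. It suffices to compare fibers at each field-valued point $\PP$, and we extend scalars to its field of definition.

By (\ref{eqn:fiber}), the fiber $\Loc(\M)_\PP$ has an exhaustive increasing filtration with quotients
$$\int_\Ran\Lambda^n(\g_\out)\otimes\M_\PP\,[n],\qquad n\geq0.$$
We show that the term with $n=0$ maps isomorphically to $\E_\PP$ and that the others vanish.

\emph{Step 1: the term $n=0$.} For $\PP'\in\Y^\circ$, let $\mathcal I$ be the dilatation of $\on{Isom}(\PP,\PP')$ along the section over the level divisor given by the two level structures. It is a smooth affine $X$-scheme, and its sections are the isomorphisms that respect the level structures. Let $\mathcal R$ be the commutative factorization algebra of functions on the jets of $\mathcal I$. As $\PP'$ varies, it is a family over $\Y^\circ$. By definition,
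$$\M_\PP=R\Gamma\big(\Y^\circ,\E\otimes\mathcal R_{S\cup\{y_a\}}\big).$$

The functor $R\Gamma(\Y^\circ,-)$ commutes with colimits \cite{DG}, hence with $\int_\Ran$. Inserting the vacuum at $S$ does not change chiral homology. The chiral homology of $\mathcal R$ is the algebra of functions on the derived scheme of sections of $\mathcal I$ \cite[\S\S4.4, 4.6]{BD1}.

That derived scheme is $\{\PP\}\times_\Y\{\PP'\}$. So the chiral homology, as a sheaf on $\Y^\circ$, is the direct image of the structure sheaf of the point $\PP$. By the projection formula, evaluation at $\PP$ is an isomorphism $\int_\Ran\M_\PP\to\E_\PP$.

\emph{Step 2: $\int_\Ran\g_\out=0$.} Let $j$ be the inclusion of the complement of the incidence divisor in $U\times\Ran$. Then $\g_\out=R\Gamma(U,\g_\PP\otimes j_*\OO)$. The $\fD$-module $\int_\Ran j_*\OO$ on $U$ has as its fiber at $y$ the cone of $H_\bullet(\Ran_y)\to H_\bullet(\Ran)$. Both spaces are contractible, so this $\fD$-module is zero.

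\emph{Step 3: the terms $n>0$.} Let $\on{add}:\Ran\times\Ran\to\Ran$ be the union map. Say that a sheaf $A$ on $\Ran$ \emph{has a unit} if it is given a map $\on{pr}_1^!A\to\on{add}^!A$ that restricts to the identity on the diagonal. Both $\g_\out$ and $\M_\PP$ have units, given by inclusion and by pullback of sections. So do their tensor products.

If $A$ and $B$ have units, the composition
$$\int_\Ran A\otimes B\longrightarrow\int_{\Ran^2}A\boxtimes B\longrightarrow\int_{\Ran^2}\on{add}^!(A\otimes B)\longrightarrow\int_\Ran A\otimes B$$
is the identity. Here the first arrow is induced by the diagonal. Thus $\int A\otimes B$ is a retract of $\int A\otimes\int B$.

Take $A=\g_\out$ and $B=\g_\out^{\otimes(n-1)}\otimes\M_\PP$. Since $\Lambda^n(\g_\out)\otimes\M_\PP$ is a summand of $A\otimes B$, its integral vanishes by Step 2.
\end{proof}

\section{The chiral modules attached to an eigensheaf}\label{sec:fact}

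Let $\F$ be a Hecke eigensheaf with eigenvalue $\sigma$ that is a $*$-extension from the substack $\Y^\circ$ of Lemma \ref{lem:cusp}. Put
$$\M_I=\Gamma_I(\F\otimes\Theta).$$
Twisting by bundles for the center of $G$ permutes the components of $\Y^\circ$ with finitely many orbits. By \cite{DG}, these components have a common finite bound $d$ on their quasi-coherent cohomological dimension. Hence every $\M_I$ lies in degrees $[0,d]$.

\ssec{Factorization}

For finite sets $I$ and $J$, let $\Omega_{I,J}\subset X^I\times U^J$ be the open locus where the points indexed by $J$ are disjoint from those indexed by $I$. Over it, $\K_{I\sqcup J}$ is the tensor product of $\K_I$ and $\KL_J$.

\begin{prop}\label{prop:fact}
Over $\Omega_{I,J}$ there are isomorphisms
$$\M_I\boxtimes\A_{\sigma,J}\xrightarrow{\ \simeq\ }\M_{I\sqcup J}.$$
They are natural in the eigensheaf $\F$, and compatible with restriction to diagonals and with the factorization of $\A_\sigma$.
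\end{prop}

\begin{proof}
Over $\Omega_{I,J}$, the loop group at the points indexed by $J$ acts on $\Y_{I\sqcup J}$, and localization is equivariant for it. So $\Loc_{I\sqcup J}$ commutes with the Hecke action at these points. Its right adjoint therefore carries $R_{\sigma,J}$-modules to $R_{\sigma,J}$-modules. In particular $\M_{I\sqcup J}$ is an $R_{\sigma,J}$-module.

Pullback of sections along $\Y_{I\sqcup J}\to\Y_I$ gives a map $\M_I\boxtimes\VV_J\to\M_{I\sqcup J}$. We take its unique $R_{\sigma,J}$-linear extension. Naturality and the compatibilities follow from uniqueness.

It remains to check that this extension is an isomorphism on the fiber at each geometric point. There $\Y_{I\sqcup J}\to\Y_I$ is a torsor under a product of copies of $G[[t]]$. So the invariants of $\M_{I\sqcup J}$ for this group are $\M_I$, and Lemma \ref{lem:eigen} applies.
\end{proof}

\sssec{}
By a \emph{collision divisor} in $X^I$ we mean a divisor $Z$ of the form $\{y_a=y_b\}$ with $a\neq b$, or $\{y_a=x\}$ with $x\in S$. Forgetting $y_a$ identifies $Z$ with $X^{I-a}$, and base change gives $\M_I|_Z\simeq\M_{I-a}$.

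\begin{lem}\label{lem:flat}
The sheaf $H^i(\M_I)$ has no non-zero sections supported on a collision divisor $Z$, and its derived restriction to $Z$ is $H^i(\M_{I-a})$.
\end{lem}

\begin{proof}
Pullback of sections gives a map $\M_{I-a}\boxtimes\OO_X\to\M_I$ on all of $X^I$, which restricts to the identity on $Z$. Hence $H^i(\M_I)\to H^i(\M_I|_Z)$ is surjective for every $i$. The long exact sequence of the triangle $\M_I(-Z)\to\M_I\to\M_I|_Z$ therefore breaks into short exact sequences.
\end{proof}

It follows that truncation commutes with the restrictions that define $\K_\Ran$. So $\M=\Gamma(\F\otimes\Theta)$ has a finite filtration in $\K_\Ran$ with quotients $\N^i[-i]$, where $\N^i_I=H^i(\M_I)$.

\ssec{From factorization modules to chiral modules}

\sssec{}
By a \emph{factorization module} we mean a collection of objects $\N_I$ in the heart of $\K_I$, one for each finite set $I$ and functorial in bijections, with two pieces of structure:
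\begin{itemize}
\item[(i)] identifications of the derived restriction $\N_I|_Z$ with $\N_{I-a}$, for each collision divisor $Z$;
\item[(ii)] isomorphisms $\N_I\boxtimes\A_{\sigma,J}\simeq\N_{I\sqcup J}$ over $\Omega_{I,J}$.
\end{itemize}
These must be compatible with each other and with the factorization of $\A_\sigma$. We also require insertion of the vacuum vector to extend to maps $\N_{I-a}\boxtimes\OO_X\to\N_I$ that induce (i).

By Proposition \ref{prop:fact} and Lemma \ref{lem:flat}, each $\N^i$ is a factorization module. A \emph{chiral module at $S$} will mean a vector space with commuting chiral actions of $\A_\sigma$ at the points of $S$. The next lemma is the usual dictionary of \cite[\S3.4]{BD1}, with the Kac--Moody action taken into account.

\begin{lem}\label{lem:dictionary}
The assignment $\N\mapsto\N_\emptyset$ is a fully faithful functor from factorization modules to chiral modules at $S$. The subalgebra $\VV\subset\A_\sigma$ acts on $\N_\emptyset$ through the given Kac--Moody action.
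\end{lem}

\begin{proof}
Stratify $X^I$ by the intersections of collision divisors. Each stratum is a space of configurations of distinct points of $U$. By (i) and (ii), the restriction of $\N_I$ to it is $\N_\emptyset\otimes\A_\sigma^{\boxtimes n}$, placed in degree zero. The strata are affinely embedded, so the Cousin complex $C^0\to C^1\to\cdots$ is a resolution of $\N_I$.

For $|I|=1$, its differential is a map
$$j_*(\N_\emptyset\otimes\A_\sigma)\longrightarrow\bigoplus_{x\in S}i_{x*}\N_\emptyset,\qquad j:U\hookrightarrow X.$$
This is the chiral action. For $|I|=2$, the vanishing of the square of the differential gives the Jacobi identity at the points $(x,x)$ and the commutation of the actions at the points $(x,x')$. The vacuum condition gives the unit axiom.

The action is equivariant for $\gh_{\kappa,\{1\}}$, which generates $j_*(\N_\emptyset\otimes\VV)$ from $j_*(\N_\emptyset\otimes1)$. So its restriction to $\VV$ is determined by the unit axiom, and is the standard action of $\VV$ on a Kac--Moody module.

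Now let $\phi:\N_\emptyset\to\N'_\emptyset$ be a map of chiral modules. It is linear for the Kac--Moody algebras, so $\phi\otimes\on{id}$ is a $\gh_{\kappa,I}$-linear map on $C^0$. By (ii), the components of $C^0\to C^1$ are the chiral action and the chiral bracket of $\A_\sigma$. Hence $\phi\otimes\on{id}$ carries $\N_I$ to $\N'_I$.

The resulting maps respect (i) and (ii), as one checks on open strata. They are the only extension of $\phi$, because $\N'_I$ embeds in its term $C^0$.
\end{proof}

Thus a chiral module at $S$ that comes from a factorization module $\N$ determines $\N$. We call $\Loc(\N)$ its \emph{localization}.

\begin{proof}[Proof of Theorem \ref{thm:local-global}]
By Lemma \ref{lem:cusp}, this section applies to $\F$. The space $H^i(\Bun_G^\infty,\F\otimes\Theta)=\N^i_\emptyset$ is a chiral module at $S$. Applying Corollary \ref{cor:modules}(a) at each point of $S$ in turn, we write it as $M^i\otimes L^{\otimes S}$.

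By Theorem \ref{thm:loc}, $\F\otimes\Theta\simeq\Loc(\M)$ has a finite filtration with quotients $\Loc(\N^i)[-i]$, for $0\leq i\leq d$. This proves (b). If all the $M^i$ vanished, then so would all the $\N^i$ and hence $\F$, which proves (a).

The cohomology of an equivariant $\fD$-module is integrable for the same group and character. So (c) follows from Corollary \ref{cor:modules}(b).
\end{proof}

\section{Multiplicity one}\label{sec:main}

Let $\Eig_\sigma(G)$ be the category of Hecke eigensheaves of Whittaker level, with eigenvalue $\sigma$, that are $*$-extensions from $\Y^\circ$. By Lemma \ref{lem:cusp}, the cuspidal eigensheaves of Whittaker level form a full subcategory, closed under direct sums and summands. It therefore suffices to prove that $\Eig_\sigma(G)$ is multiplicity-free. We may assume that it is non-zero.

\ssec{Concentration in one degree}

\sssec{}\label{sssec:N0}
Apply Corollary \ref{cor:modules}(c) at each point of $S$ in turn. We find that the chiral modules at $S$ that are $(J_m,\psi)$-integrable at every point form a multiplicity-free category.

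By Lemma \ref{lem:dictionary} and Section \ref{sssec:mf}, the same is true of the factorization modules $\N$ for which $\N_\emptyset$ has this property. This category contains the modules $\N^i$ attached to any $\F\in\Eig_\sigma(G)$, so it is non-zero. Let $\N_\sigma$ be its simple object and put
$$\E_\sigma=\Loc(\N_\sigma).$$
This complex lies in degrees $\leq0$. It is non-zero, since every $\F\otimes\Theta$ is an iterated extension of shifts of its multiples. Let $-e$ be the largest degree in which it has non-zero cohomology.

\begin{prop}\label{prop:concentration}
For every $\F\in\Eig_\sigma(G)$ there is a vector space $V_\F$ such that
$$\Gamma(\F\otimes\Theta)\simeq V_\F\otimes\N_\sigma[-e].$$
Consequently $\F\otimes\Theta\simeq V_\F\otimes\E_\sigma[-e]$.
\end{prop}

\begin{proof}
Assume $\F\neq0$ and put $\M=\Gamma(\F\otimes\Theta)$. Write $\N^i=V_i\otimes\N_\sigma$, and let $n$ be the largest index with $V_n\neq0$. We have a triangle
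$$\tau^{<n}\M\longrightarrow\M\xrightarrow{\ \pi\ }V_n\otimes\N_\sigma[-n].$$

Apply $\Loc$. The first term becomes a finite extension of the complexes $V_i\otimes\E_\sigma[-i]$ with $i<n$, so it lies in degrees $<n-e$. Therefore $\Loc(\pi)$ induces an isomorphism
$$H^{n-e}(\F\otimes\Theta)\xrightarrow{\ \simeq\ }V_n\otimes H^{-e}(\E_\sigma).$$
The right side is non-zero, and $\F$ lies in degree zero. Hence $n=e$.

The target of $\Loc(\pi)$ now lies in degrees $\leq0$, and the composition of $\Loc(\pi)$ with the projection to $H^0$ is an isomorphism. So there is a map
$$s:\Loc(V_e\otimes\N_\sigma[-e])\longrightarrow\F\otimes\Theta$$
for which $s\circ\Loc(\pi)$ is the counit. Its adjoint $s':V_e\otimes\N_\sigma[-e]\to\M$ satisfies $s'\circ\pi=\on{id}_\M$.

Thus $\M$ is a retract of an object concentrated in degree $e$, and $\pi$ is an isomorphism. The last assertion follows from Theorem \ref{thm:loc}.
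\end{proof}

\ssec{Morphisms}

\begin{prop}\label{prop:ff}
The functor $\F\mapsto\N^e$, from $\Eig_\sigma(G)$ to factorization modules, is fully faithful.
\end{prop}

\begin{proof}
By Theorem \ref{thm:loc} and Proposition \ref{prop:concentration}, maps of $\fD$-modules $f:\F_1\to\F_2$ correspond bijectively to maps $\N_1^e\to\N_2^e$ in $\K_\Ran$. If $f$ is a map of eigensheaves, then $\Gamma(f)$ respects factorization, by Proposition \ref{prop:fact}. We must prove the converse.

Suppose that $\Gamma(f)$ respects factorization, and fix $z\in U$. By Section \ref{sssec:eigen}, it suffices to show, for each finite-dimensional $V\in\Rep(\Gch)$, that the two maps
$$V_z\star\F_1\rightrightarrows\F_2\otimes V_{\sigma,z}$$
formed from $f$ and the two Hecke isomorphisms are equal. Their source is isomorphic to $\F_1\otimes V_{\sigma,z}$.

Let $\Gamma^z$ be the functor of Section \ref{sec:loc} for the set $S\cup\{z\}$, with $m_z=0$. Thus $\Gamma^z_I$ is the restriction of $\Gamma_{I\sqcup\{*\}}$ to $y_*=z$. It commutes with $V_z\star-$, because its left adjoint does and $V$ is dualizable. By Theorem \ref{thm:loc}, we may compare our two maps after tensoring with $\Theta$ and applying $\Gamma^z$.

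Over the open stratum of $X^I$, where the points are distinct and avoid $S\cup\{z\}$, Proposition \ref{prop:fact} gives
$$\Gamma^z_I(\F_k\otimes\Theta)\simeq\N^e_{k,\emptyset}\otimes\A_{\sigma,z}\otimes\A_\sigma^{\boxtimes I}\,[-e],\qquad k=1,2.$$
The proof of Lemma \ref{lem:flat} applies to $S\cup\{z\}$. It shows that $\Gamma^z_I(\F_k\otimes\Theta)$ lies in degree $e$ on all of $X^I$ and has no sections supported off the open stratum. So it is enough to compare the maps over that stratum.

There the Hecke isomorphism at $z$ is that of the factor $\A_{\sigma,z}$, while $f$ acts only on the factor $\N^e_{1,\emptyset}$. The two maps therefore agree.
\end{proof}

The functor of Proposition \ref{prop:ff} preserves direct sums and takes values in the multiplicity-free category of Section \ref{sssec:N0}. This proves Theorem \ref{thm:main} for self-dual groups.

\begin{rem}
The only property of $(J_m,\psi)$ used in this section is Corollary \ref{cor:modules}(c). For self-dual groups, the theorem therefore holds for any choice of connected subgroups of $G[[t]]$ and characters at the points of $S$, provided that the corresponding integrable $\gh_\crit$-modules with central character $\chi_x$ form multiplicity-free categories.
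\end{rem}

\ssec{The general case}\label{ssec:descent}

Let $G$ be any simply-laced group with connected center. Choose $\widetilde G\to G$ as in Lemma \ref{lem:cover}, with kernel a central torus $Z$. Then $\Gch$ is a subgroup of the dual group of $\widetilde G$, with quotient the torus dual to $Z$. Let $\widetilde\sigma$ be the local system induced from $\sigma$.

The map $\Bun^m_{\widetilde G}\to\Bun_G^m$ is a torsor under the smooth group $\Bun_Z^m$. Pullback along it intertwines the Hecke functors with restriction of representations to $\Gch$. It also preserves Whittaker level and the property of being a $*$-extension from $\Y^\circ$. So it defines a faithful functor
$$\Eig_\sigma(G)\longrightarrow\Eig_{\widetilde\sigma}(\widetilde G)$$
that preserves direct sums.

This functor is full. Indeed, let $f$ be a map of eigensheaves between two pullbacks. Like any map of equivariant $\fD$-modules, it commutes with the action of the identity component of $\Bun_Z^m$. The Hecke isomorphisms at $z\in U$ for the characters $\nu\in X_*(Z)$ of the quotient torus are the equivariance isomorphisms for the bundles $\OO(\nu z)$, so $f$ commutes with these too.

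These bundles meet every component of $\Bun_Z^m$. Hence $f$ is equivariant and descends to $\Bun_G^m$. The descended map respects the eigensheaf structures, since every irreducible representation of $\Gch$ is the restriction of a representation of the dual group of $\widetilde G$.

We have shown that $\Eig_{\widetilde\sigma}(\widetilde G)$ is multiplicity-free. By Section \ref{sssec:mf}, so is $\Eig_\sigma(G)$. This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
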